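# Arithmetic Weil–Petersson volumes. Mean values of analytic torsion, recursion and zeta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hyperbolic metric makes the line bundle $\kappa$, on the moduli stack of pointed stable curves over $\mathbb Z$, a continuous Hermitian line bundle. Its degree is the Weil–Petersson volume. We give an explicit recursion for its height in genus $0$ and $1$, with any number of marked points, and for $\overline{\mathscr M}_2$.

In genus $0$ and $1$ the height is a rational combination of $1$, $\log 2$ and $\zeta'(-1),\zeta'(-3),\dots$. This is an arithmetic counterpart of Wolpert's rationality theorem. We also evaluate the Weil–Petersson mean of $\log Z'(1)$ over punctured spheres, where $Z$ is the Selberg zeta function, and its analogues in genus $1$ and $2$.

These results come from a closed formula, valid in every genus, for the average of the logarithm of the Quillen norm over Fenchel–Nielsen twists.

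**Contents.** 1. Introduction. 2. Moduli of pointed curves and related notions. 3. Grafting polydiscs: a proof of Theorem A. 4. Unfolding the height: a proof of Theorem B. 5. Zeta values: proofs of Theorem C and Corollary 1.4.

## 1. Introduction

The subject of this article is the height of the moduli space of pointed stable curves with respect to the Weil–Petersson metric.

Fix $g,n$ with $\chi:=2g-2+n>0$, and put $d:=3g-3+n$. Let $\overline{\mathscr M}_{g,n}$ be the moduli stack of $n$-pointed stable curves of genus $g$ over $\mathbb Z$. Let $\kappa=\langle\omega(D),\omega(D)\rangle$ be the Deligne pairing of the relative canonical bundle twisted by the marked points. With the norm induced by the hyperbolic metric of the fibers, it becomes a Hermitian line bundle $\overline\kappa$, whose Chern form is $\omega_{WP}/2\pi^2$.

The curvature formula of Takhtajan–Zograf [TZ] was refined by Freixas [Fr] and Finski [Fi1], [Fi2]. By their work, the renormalized Quillen norms of surfaces with cusps extend continuously over the boundary, and they agree up to constants with the norms on powers of $\overline\kappa$. Hence both of the numbers
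$$v_{g,n}:=\frac{1}{d!}\int_{\mathscr M_{g,n}}c_1(\overline\kappa)^d,\qquad \widehat v_{g,n}:=\frac1{(d+1)!}\,\widehat{\deg}\ \widehat c_1(\overline\kappa)^{d+1}\tag{1.1}$$
are defined. The first is rational by a theorem of Wolpert, reproved in [Fi1]. It was computed by Zograf [Zo] in genus $0$ and by Mirzakhani [Mi] in general.

We call $\widehat v_{g,n}$ the *arithmetic Weil–Petersson volume*. We know of no earlier evaluation of it with $d>0$. Exact heights are available, for instance, for modular curves (Bost, Kühn [Kü]), for toric varieties [BPS] and for the line with three weighted points [AB]. In our case the potential of the metric is the classical Liouville action, which has no known closed form even on $\mathscr M_{0,4}$. We show that its averages over twists do have one.

To state this, write $\arg\Gamma=\operatorname{Im}\log\Gamma$ and define
$$\log R(x_1,x_2,x_3):=\frac1{x_1}\Big(2\arg\Gamma(1+ix_1)-\sum_{\pm,\pm}\arg\Gamma\Big(\frac{1+ix_1\pm ix_2\pm ix_3}{2}\Big)\Big),\qquad r:=R\,e^{-\pi/(2x_1)},\tag{1.2}$$
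$$S(x_1,x_2,x_3):=\sum_{k=1}^3\Big(4\int_0^{x_k}\arg\Gamma(1+iy)\,dy-\pi x_k\Big)-4\sum_{\pm,\pm}\int_0^{(x_1\pm x_2\pm x_3)/2}\arg\Gamma\big(\tfrac12+iy\big)\,dy.\tag{1.3}$$
The function $R$ is real analytic on $\mathbb R^3$. The function $S$ is symmetric, and $\partial S/\partial x_1=2x_1\log r$.

**Construction 1.1.** Let $P=\{\gamma_1,\dots,\gamma_d\}$ be a pants decomposition. Give $\gamma_j$ the length $2\pi x_j$, and give each cusp the length $0$. We evaluate $R$, $r$, $S$ on a pair of pants by inserting its boundary lengths divided by $2\pi$.

Let $\rho_j$ be the product of the values of $r$ on the two sides of $\gamma_j$, with $x_j$ as first argument. Let $R_k$ be the value of $R$ on the pants containing the $k$-th cusp, with that cusp as first argument. Put
$$\Phi_P(x):=\sum_{j}x_j^2\log\rho_j-\sum_{\text{pants }Q}S(Q).$$
Then
$$d\Phi_P=\sum_jx_j^2\,d\log\rho_j,\qquad \Phi_P=\pi\sum_jx_j+O(|x|^2)\quad\text{as }x\to0.\tag{1.4}$$
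We denote by $\langle f\rangle_{P,x}$ the average of $f$ over the torus of Fenchel–Nielsen twists, the lengths being fixed.

Let $Z(s)=\prod_\gamma\prod_{k\ge0}(1-e^{-(s+k)\ell(\gamma)})$, where $\gamma$ runs over the oriented primitive closed geodesics. Up to a constant depending on $(g,n)$, the number $Z'(1)$ is the analytic torsion [Fi2].

Let $\tau$ be the period matrix of the compactified surface, for a symplectic basis whose $a$-cycles span the same lattice as the curves of $P$. The number $\det\operatorname{Im}\tau$ does not depend on the choice of such a basis. It equals $1$ if $g=0$.

**Theorem A (Mean value theorem).** *For all $g,n$, all $P$ and all $x\in\mathbb R_{>0}^d$,*
$$\Big\langle\log\frac{Z'(1)}{\det\operatorname{Im}\tau}\Big\rangle_{P,x}=\frac16\Big(\Phi_P+\sum_{j=1}^d\log\rho_j+\sum_{k=1}^n\log R_k\Big)+c_{g,n},$$
*where $c_{g,n}:=\log(2^g\pi\chi)+\chi\big(4\zeta'(-1)+\tfrac19\log2\big)$.*

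**Remark 1.2.** a) Up to normalization, $S$ is the classical limit of the DOZZ three-point function. The functions $r$ and $S$ were obtained from the geometry of a pair of pants by Hadasz–Jaskólski [HJ]; see also Fırat [Fır].

b) In Liouville field theory, the classical action is expressed as a critical value of a sum of three-point functions and a classical conformal block [ZZ], [HJP], [NRS], [TV]. In that language, Theorem A says that the block disappears on averaging over twists, for arbitrary lengths. Our proof does not use conformal blocks.

Now suppose that $n\ge1$ or $(g,n)=(2,0)$. The identities of McShane and Mirzakhani give a partition of unity $\sum_PW_P=1$ on Teichmüller space, in which $W_P$ is an elementary function of the lengths of $P$ (Construction 2.3). For functions $f_P(x)$ put
$$\mathscr I[f]:=\sum_{[P]}\frac1{|\operatorname{Aut}P|}\int_{\mathbb R_{>0}^d}W_P(x)\,f_P(x)\prod_j2x_j\,dx_j.\tag{1.5}$$
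The sum is over the finitely many topological types of $P$. The group $\operatorname{Aut}P$ is the stabilizer of $P$ in the mapping class group, modulo the Dehn twists along $P$.

If $g\le1$ or $(g,n)=(2,0)$, then $\kappa=\sum m_\Delta\Delta$ is a rational combination of boundary divisors [AC]. The coefficients are as follows.

- For $g=0$, $m_\Delta=\frac{(k-1)(n-k-1)}{n-1}$ when $\Delta$ separates $k$ points from the others.
- For $g=1$, $m_\Delta=\frac n{12}$ for the non-separating node, and $m_\Delta=k-1$ for a rational tail with $k$ marked points.
- For $(g,n)=(2,0)$, $m_\Delta=\frac15$ for the non-separating node and $m_\Delta=\frac75$ for the separating one.

Let $m_j$ be the coefficient of the divisor reached by pinching $\gamma_j$. For the non-separating divisor put $\widehat v(\Delta):=\frac12\widehat v_{g-1,n+2}$. For a separating one put $\widehat v(\Delta):=\widehat v'v''+v'\widehat v''$, using the numbers (1.1) of the two components, and halve this when $(g,n)=(2,0)$.

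**Theorem B (Recursion theorem).** *Let $g\le1$ or $(g,n)=(2,0)$, and let $d\ge1$. Then*
$$(d+1)\,\widehat v_{g,n}=\sum_\Delta m_\Delta\,\widehat v(\Delta)+\chi\,\widehat v_{0,3}\,v_{g,n}+\mathscr I\Big[\Phi_P-\sum_jm_j\log\rho_j\Big].$$
*The initial value is $\widehat v_{0,3}=24\zeta'(-1)-1+\frac53\log2$.*

**Remark 1.3.** a) The initial value is known; see (2.2).

b) The genus is restricted because the proof needs a section of a power of $\kappa$ without zeros on $\mathscr M_{g,n}$. We do not determine $\widehat v_{g,n}$ for $g\ge3$, or for $g=2$ and $n\ge1$.

For $n\geq 1$ the integrals in Theorem B can be evaluated. Let $\gamma_E$ be Euler's constant, and put
$$\mathscr Z_k:=\mathbb Q+\mathbb Q\log2+\sum_{j=1}^k\mathbb Q\,\zeta'(1-2j).$$
For $g=0,1,2$, let $\Xi$ be $1$, $\operatorname{Im}\tau\,|\eta(\tau)|^4$ and $\det\operatorname{Im}\tau\,|f_{10}(\tau)|^{1/5}$ respectively. Here $f_{10}$ is Igusa's cusp form of weight $10$, with coprime integral Fourier coefficients. Let $\mathbb E_{g,n}$ denote the Weil–Petersson mean over $\mathscr M_{g,n}$.

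**Theorem C (Rationality theorem).**

*1) For $g\le1$ and all $n$, we have $\widehat v_{g,n}\in\mathscr Z_{d+1}$.*

*2) For $g\le2$ and $n\ge1$, we have $\displaystyle\mathbb E_{g,n}\Big[\log\frac{Z'(1)}{\pi\chi\,\Xi}\Big]\in\mathscr Z_{d+1}+\mathbb Q\gamma_E$.*

The proof is a finite algorithm for the rational coefficients. Here are its first outputs.

**Corollary 1.4.** *We have*
$$\widehat{\deg}\,\big(\widehat c_1(\overline\kappa)^2\,|\,\overline{\mathscr M}_{0,4}\big)=-480\,\zeta'(-3)+48\,\zeta'(-1)+\tfrac{64}{15}\log2-\tfrac{14}3,$$
$$\widehat{\deg}\,\big(\widehat c_1(\overline\kappa)^2\,|\,\overline{\mathscr M}_{1,1}\big)=-10\,\zeta'(-3)+\zeta'(-1)+\tfrac7{60}\log2-\tfrac7{72},$$
$$\mathbb E_{0,4}\big[\log Z'(1)\big]=-80\,\zeta'(-3)-16\,\zeta'(-1)-\tfrac43\gamma_E+\log\pi+\tfrac{17}{45}\log2-\tfrac{13}9\approx1.409.$$

**Remark 1.5.** Wolpert [W4] asked whether Mirzakhani's approach applies to other integrals. Her integration formula treats sums over simple geodesics, whereas $Z$ involves all closed geodesics. The results of Naud [Na] and He–Wu [HW] on Weil–Petersson averages of determinants are asymptotic as $g\to\infty$. Ours are exact at fixed $(g,n)$.

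The article is organized as follows. Section 2 collects the known results that we use. In Section 3 we fill each torus of twists by a holomorphic polydisc and prove Theorem A. In Section 4 we deduce Theorem B. In Section 5 we evaluate the integrals by Fourier transform.

**Notation.** Degrees and integrals on moduli stacks are taken in the orbifold sense. We write $\mathbb D$ for the closed unit disc and $\mathbb D^*=\mathbb D\setminus\{0\}$. "Holomorphic on $\mathbb D^d$" means holomorphic on a neighborhood.

## 2. Moduli of pointed curves and related notions

This section contains no new results. Sections 2.1 and 2.2 concern $\overline\kappa$ and its height, Section 2.3 concerns projective structures, and Section 2.4 defines the weights $W_P$.

### 2.1. The Hermitian line bundle $\overline\kappa$

As in [Fr], the hyperbolic norm on $\omega$ is normalized by $\|dz\|^2=2(\operatorname{Im}z)^2$ on the upper half-plane. A *cusp coordinate* is a holomorphic coordinate $\xi$ in which the hyperbolic metric is $|d\xi|/|\xi\log|\xi||$. Let $\lambda$ be the determinant of the Hodge bundle, and let $\psi_k$ be the cotangent line at the $k$-th marked point.

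**Theorem 2.1** (Wolpert [W1], [W2]; Freixas [Fr, §4 and Theorem 6.1]; cf. [Fi1], [Fi2]).

*a) On a nodal curve, give $\kappa$ the product of the norms coming from the components of the pointed normalization. The resulting norm is continuous on $\overline{\mathscr M}_{g,n}(\mathbb C)$. The clutching isomorphisms for $\kappa$ are defined over $\mathbb Z$ and are isometries.*

*b) In Fenchel–Nielsen coordinates with lengths $2\pi x_j$ and twists $x_j\theta_j$, we have $c_1(\overline\kappa)=\frac1{2\pi}\sum d(x_j^2)\wedge d\theta_j$.*

*c) There is an isomorphism $\lambda^{12}\otimes\mathscr O(-\partial\mathscr M_{g,n})\otimes\psi_1\cdots\psi_n\to\kappa$ over $\mathbb Z$ with the following property. On a smooth curve, let $\Omega$ be the wedge of the differentials with $a$-periods $2\pi i\delta_{jk}$, and let $\xi_k$ be cusp coordinates. Then the image $e$ of $\Omega^{12}\otimes1\otimes d\xi_1\cdots d\xi_n$ satisfies*
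$$\log\|e\|=6\log\frac{\chi\det(4\pi\operatorname{Im}\tau)}{E_{g,n}\,Z'(1)}+\chi\big(12\zeta'(-1)-\tfrac12\big),\tag{2.1}$$
*where $\log E_{g,n}=\frac{g+2-n}3\log2-\frac n2\log\pi+\chi\big(2\zeta'(-1)-\frac14+\frac12\log2\pi\big)$.*

For $\mathbb P^1\setminus\{0,1,\infty\}$ we have $|dz/d\xi|=16$ at $z=0$. The value of $Z'(1)$ recorded in [Fr, §1], which rests on the Bost–Kühn formula, equals $2^{19/9}\pi e^{4\zeta'(-1)}$. So (2.1) gives
$$\widehat v_{0,3}=24\zeta'(-1)-1+\tfrac53\log2.\tag{2.2}$$

### 2.2. Heights and maximally degenerate curves

By Theorem 2.1, the norm on $\kappa$ is continuous and semipositive. So heights are defined [Zh], and $c_1(\overline\kappa)^d$ gives no mass to the boundary. On a stack, one computes heights on a finite cover by a projective scheme and divides by its degree. For a rational section $s$ of $\kappa^N$, the induction formula [CT] reads
$$N\,\widehat{\deg}\,\widehat c_1(\overline\kappa)^{d+1}=\widehat{\deg}\big(\widehat c_1(\overline\kappa)^d\,|\operatorname{div}s\big)-\int\log\|s\|\,c_1(\overline\kappa)^d.\tag{2.3}$$
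Functions with logarithmic singularities along a divisor are integrable for $c_1(\overline\kappa)^d$.

We call $z$, $1-z$, $1/z$ the *standard coordinates* at $0,1,\infty$. Pinching all curves of $P$ gives a stable curve $X_P$ over $\mathbb Z$, made of $\chi$ copies of $(\mathbb P^1;0,1,\infty)$. Opening its nodes by $zz'=q_j$, in standard coordinates, gives its universal deformation, both analytically and formally over $\mathbb Z$. By Theorem 2.1a),
$$\text{a generator over }\mathbb Z\text{ of the fiber of }\kappa\text{ at }X_P\text{ has norm }\exp(-\chi\,\widehat v_{0,3}).\tag{2.4}$$
As $q\to0$, the hyperbolic metrics converge smoothly on compact sets away from nodes and cusps. The same holds near every stable curve [W2], [Fr, §4].

### 2.3. Projective structures

Let $\sigma_F$ be the Fuchsian projective structure of a punctured surface $X$. We consider the projective structures $\sigma$ for which the difference of Schwarzians $\sigma-\sigma_F$ has at most simple poles at the cusps. This difference is a cotangent vector to Teichmüller space.

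Let $\sigma_{QF}$ be the quasi-Fuchsian structure with a fixed second end. It depends holomorphically on $X$. By McMullen [McM2, Theorem 7.1], the differential of the $(1,0)$-form $\sigma_F-\sigma_{QF}$ is a nonzero constant multiple of $\omega_{WP}$; see also [ZT]. We use this in the following form.

**Proposition 2.2.** *There is a constant $c$ such that, for every local holomorphic frame $e_0$ of $\kappa$, the $(1,0)$-covector*
$$\alpha(X,\sigma):=2\,\partial\log\|e_0\|+c\,(\sigma-\sigma_F)\tag{2.5}$$
*depends holomorphically on $(X,\sigma)$.*

*Proof.* Choose $c$ so that the $(1,0)$-form $\alpha(X,\sigma_{QF})$ is closed, hence holomorphic. Then add the holomorphic term $c(\sigma-\sigma_{QF})$. ∎

Under a change of frame, (2.5) transforms like a connection form. So it defines a connection on $\kappa$ along any smooth family of projective structures. For Fuchsian structures this is the Chern connection.

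### 2.4. McShane identities

Put
$$\mathcal D(a,u):=\frac1a\int_{-a}^a\frac{ds}{1+e^{\pi(u+s)}},\qquad \mathcal D(0,u):=\frac2{1+e^{\pi u}}.$$
Consider a hyperbolic surface with geodesic boundaries or cusps which is not a pair of pants. Choose one boundary or cusp, the *root*, of length $2\pi a$. An embedded pair of pants containing the root has one of the following types, and we attach a kernel to it. All lengths are divided by $2\pi$.

- **Type 1.** It has a second boundary or cusp $b$ of the surface, and one interior curve $c$. The kernel is $\frac12\big(\mathcal D(a,c+b)+\mathcal D(a,c-b)\big)$.
- **Type 2.** It has two distinct interior curves $b,c$. The kernel is $\mathcal D(a,b+c)$.
- **Type h.** It is glued to itself along one interior curve $b$. The kernel is $\mathcal D(a,2b)$.

Mirzakhani's identity [Mi, §4] says that the sum of the kernels over all such pants equals $1$.

**Construction 2.3.** For $n\ge1$, apply the identity with the first cusp as root. In each term, remove the pair of pants. On each remaining component that is not a pair of pants, apply the identity again, averaged over the choice of a root among its geodesic boundaries. Iterating, we get $1=\sum_PW_P$. Each $W_P$ is a finite sum of products of kernels, with positive rational coefficients.

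For $(g,n)=(2,0)$, start instead from McShane's identity [McS]
$$\sum\frac2{3\pi}\arctan e^{-\ell(\gamma)/4-\ell(\gamma')/2}=1.$$
The sum is over disjoint simple closed geodesics $\gamma,\gamma'$, with $\gamma$ separating and $\gamma'$ non-separating. Then apply Mirzakhani's identity to the one-holed torus bounded by $\gamma$ that does not contain $\gamma'$.

Each kernel is bounded, and decays exponentially once the new lengths exceed the old ones. So all polynomials are integrable against $W_P\,dx$. Unfolding the sum over $P$ and using Theorem 2.1b), we get, for integrable $f$,
$$\frac1{d!}\int_{\mathscr M_{g,n}}f\,c_1(\overline\kappa)^d=\mathscr I\big[\langle f\rangle_{P,x}\big].\tag{2.6}$$

## 3. Grafting polydiscs: a proof of Theorem A

In Section 3.1 we identify $r$ and $R$ as conformal radii. In Section 3.2 we prove a mean value formula for $\overline\kappa$, which is the main step of the article. In Section 3.3 we deduce Theorem A.

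### 3.1. The conformal radius of a pair of pants

Let $Q$ be a hyperbolic pair of pants with boundary lengths $2\pi x_1,2\pi x_2,2\pi x_3\ge0$. Attach a flat half-infinite cylinder to each geodesic boundary. The resulting surface $\widehat Q$ is $\mathbb P^1\setminus\{0,1,\infty\}$.

The cylinder attached to a boundary of length $2\pi x$ is $\{0<|u|\le1\}$ for a holomorphic coordinate $u$. This coordinate extends to a collar in $Q$, where the hyperbolic metric is $x|du|/(|u|\cos(x\log|u|))$. The charts $u^{ix}$ extend the Fuchsian structure of $Q$ to a projective structure on $\widehat Q$. We normalize $u$, and the cusp coordinates, to have positive derivative in the standard coordinate.

The following computation is due to Hadasz–Jaskólski [HJ]. We include it to fix the branch and the normalization.

**Lemma 3.1.** *At the first puncture, $dz/du=r(x_1,x_2,x_3)$ if $x_1>0$, and $dz/d\xi=R(0,x_2,x_3)$ if $x_1=0$.*

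*Proof.* Suppose first that all $x_k>0$. Denote the derivative $dz/du$ at the puncture by $\tilde r$. The Schwarzian of the projective structure has double poles with leading coefficients $(1+x_k^2)/2$, and these determine it. Hence $u^{ix_1}=\tilde r^{-ix_1}y_+/y_-$, where
$$y_\pm=z^{\pm ix_1/2}\ {}_2F_1\Big(\frac{1\pm ix_1+ix_2+ix_3}2,\frac{1\pm ix_1+ix_2-ix_3}2;1\pm ix_1;z\Big).$$
By Gauss's connection formula, the coefficient in $y_\pm$ of the solution holomorphic at $z=1$ is
$$C_\pm=\Gamma(1\pm ix_1)\,\Gamma(-ix_2)\Big/\prod_{\epsilon=\pm1}\Gamma\Big(\frac{1\pm ix_1-ix_2+i\epsilon x_3}2\Big).$$
So $\tilde r^{-ix_1}C_+/C_-$ is a fixed point of the holonomy around $z=1$. The chart $u^{ix_1}$ develops $Q$ into the right half-plane, so this fixed point is purely imaginary. Taking arguments gives
$$x_1\log\tilde r-x_1\log r\in\pi\mathbb Z.\tag{3.1}$$

In the coordinate $\xi=ue^{-\pi/(2x)}$ the collar metric is $x|d\xi|/|\xi\sin(x\log|\xi|)|$. It becomes the cusp metric at $x=0$. The compact core of $Q$ varies continuously with the lengths in $[0,\infty)^3$. Therefore nearby surfaces $\widehat Q$ are related by $(1+o(1))$-quasiconformal maps that are the identity in $\xi$ near the punctures.

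It follows that $dz/d\xi=\tilde re^{\pi/(2x_1)}$ extends to a positive continuous function on $[0,\infty)^3$. So the left side of (3.1) is constant, and it tends to $0$ as $x_1\to0$. This proves both claims. ∎

### 3.2. The mean value of the norm on $\kappa$

**Construction 3.2.** Fix $P$ and $x\in\mathbb R_{>0}^d$. For $w\in\mathbb D^d$, glue the surfaces $\widehat Q$ by $uu'=w_j$, where $u,u'$ are the coordinates on the two sides of $\gamma_j$. We get a holomorphic family $X(x,w)$ of stable curves over $\mathbb D^d$, with $X(x,0)=X_P$.

The gluing reads $u^{ix_j}u'^{\,ix_j}=w_j^{ix_j}$, so it is projective. Thus for $w\in(\mathbb D^*)^d$ we get a projective structure $\sigma(x,w)$, holomorphic in $w$ and smooth in $(x,w)$. This is the complex earthquake of McMullen [McM1], taken modulo Dehn twists. For $w_j=e^{i\theta_j}$, the surface is hyperbolic with lengths $2\pi x_j$ and twists $\varepsilon x_j\theta_j$, and $\sigma=\sigma_F$. Here $\varepsilon=\pm1$ is a universal sign reflecting the orientation convention for twists.

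Near a puncture, $u$ is holomorphic in $(z,x)$ by the hypergeometric formula. So for small $w$ the family is holomorphic in $(x,w)$, with $x$ allowed to be slightly complex. It is therefore induced from the universal deformation of $X_P$. The normal line to the divisor $q_j=0$ is the tensor product of the two tangent lines at the node (see [W3]). Hence Lemma 3.1 gives
$$q_j=w_j\,U_j(x,w),\qquad U_j\text{ holomorphic},\qquad U_j(x,0)=\rho_j(x).\tag{3.2}$$

Let $e(x,w)$ be the image of $\Omega^{12}\otimes w_1\cdots w_d\otimes d\xi_1\cdots d\xi_n$ under the isomorphism of Theorem 2.1c). Here the $\xi_k$ are the cusp coordinates of the pants, and the $a$-cycles span the lattice of $P$. This lattice contains all vanishing cycles, so $\Omega$ is a frame of $\lambda$ on the nodal fibers as well. Thus $e(x,\cdot)$ is a holomorphic frame of $\kappa$ over $\mathbb D^d$.

**Proposition 3.3.** *Every holomorphic frame $e$ of $\kappa$ along the family $X(x,\cdot)$ over $\mathbb D^d$ satisfies*
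$$\langle\log\|e\|\rangle_{P,x}=\log\|e(0)\|-\Phi_P(x).$$

*Proof.* The logarithm of the modulus of a unit is pluriharmonic. So the number $M(x):=\langle\log\|e\|\rangle_{P,x}-\log\|e(0)\|$ does not depend on the frame, and we may use the frame $e(x,w)$ above. In Step 1 we extend the derivatives of $\log\|e\|$ holomorphically from the torus to the punctured polydisc. In Step 2 we find their limits at the center. In Step 3 we integrate in $x$.

**Step 1.** The structures $\sigma(x,w)$ define a connection on $\kappa$ over $\mathbb R_{>0}^d\times(\mathbb D^*)^d$. Write its form in the frame $e$ as
$$\alpha=\sum_kA_k\,dx_k+\sum_kB_k\frac{dw_k}{w_k}.$$
Locally $e=Fe_0$ and $\alpha=d\log F+\sum\alpha_l\,dt_l$, where the $t_l$ are holomorphic coordinates on Teichmüller space. The functions $F$ and $t_l$ are holomorphic in $w$, and so are the $\alpha_l$ by Proposition 2.2. Hence $A_k$ and $B_k$ are holomorphic in $w\in(\mathbb D^*)^d$.

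On the locus $|w_1|=\dots=|w_d|=1$ the connection is the Chern connection. On that locus, therefore,
$$\operatorname{Re}\alpha=d\log\|e\|,\qquad \frac i{2\pi}d\alpha=\frac{\varepsilon}{2\pi}\sum_jd(x_j^2)\wedge d\theta_j.\tag{3.3}$$

**Step 2.** We work in the chart $q$ around $X_P$, with a holomorphic frame $e_0$ of $\kappa$ on the whole chart. The ratio $F=e/e_0$ is a holomorphic unit in $w$. By Cauchy's formula it is smooth in $(x,w)$ near $w=0$.

For a projective structure $\sigma$, let $\{\sigma,z\}$ be its Schwarzian in the standard coordinate on one side of the $j$-th node. Put
$$\operatorname{Res}_j\sigma:=\frac1{2\pi i}\oint z\,\{\sigma,z\}\,dz,$$
where the integral is over a fixed small circle. The Kodaira–Spencer class of $q_j\partial/\partial q_j$ is represented by $z\,\partial/\partial z$ on the gluing annulus. So the covector $\sigma-\sigma_F$ is a universal multiple of $\sum_j(\operatorname{Res}_j\sigma-\operatorname{Res}_j\sigma_F)\,dq_j/q_j$. Consequently, for some constant $c'$,
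$$\alpha=d\log F+\sum_j\big(c'\operatorname{Res}_j\sigma-h_j(q)\big)\frac{dq_j}{q_j},\qquad h_j:=c'\operatorname{Res}_j\sigma_F-2q_j\frac{\partial}{\partial q_j}\log\|e_0\|.\tag{3.4}$$

We claim that $h_j\to c'/2$ as $q\to0$. The function $h_j$ is holomorphic off the axes, by Proposition 2.2. So it is unchanged by convolution with a fixed radial bump function in the variables $\log q_1,\dots,\log q_d$. The first term of $h_j$ tends to $c'/2$, because the hyperbolic metrics converge and a cusp has Schwarzian $\frac1{2z^2}+O(\frac1z)$. After convolution, the second term is bounded by a constant times the oscillation of $\log\|e_0\|$ on the support of the bump. This tends to $0$ by Theorem 2.1a), which proves the claim.

On the fixed circle, $\sigma(x,w)$ converges as $w\to0$ to the projective structure of $\widehat Q$. So $\operatorname{Res}_j\sigma\to(1+x_j^2)/2$. By (3.2) and (3.4), as $w\to0$,
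$$B_k\to\frac{c'}2x_k^2,\qquad A_k\to\frac{\partial}{\partial x_k}\log F(x,0)+\frac{c'}2\sum_jx_j^2\,\frac{\partial\log\rho_j}{\partial x_k}.\tag{3.5}$$
In particular, the Laurent series of $A_k$ and $B_k$ on $(\mathbb D^*)^d$ contain no negative powers. Hence the limits (3.5) equal the averages $\langle B_k\rangle_{P,x}$ and $\langle A_k\rangle_{P,x}$.

**Step 3.** Average the coefficient of $dx_k\wedge d\theta_k$ in the second equation of (3.3). This gives $-\partial\langle B_k\rangle/\partial x_k=2\varepsilon x_k$, so $c'=-2\varepsilon$. Now average the first equation of (3.3). By (3.5) and (1.4), we get $dM=-\varepsilon\,d\Phi_P$.

As $x\to0$, the moduli of the collars of all the $\gamma_j$ tend to infinity. So the entire polydisc is mapped into an arbitrarily small neighborhood of $X_P$. Computing $M$ with the frame $e_0$, we see that $M(x)\to0$. Hence $M=-\varepsilon\Phi_P$.

Finally, $-\log\|e\|$ is plurisubharmonic in $w$, so $M\le0$. By (1.4), $\Phi_P>0$ for small $x$. Thus $\varepsilon=1$. ∎

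### 3.3. Proof of Theorem A

At $w=0$, the differentials in $\Omega$ have integral residues and form a basis over $\mathbb Z$. By (3.2) and Lemma 3.1, $e(x,0)$ is therefore a generator over $\mathbb Z$ multiplied by $\pm\prod\rho_j^{-1}\prod R_k^{-1}$. So (2.4) and Proposition 3.3 give
$$\langle\log\|e\|\rangle_{P,x}=-\chi\,\widehat v_{0,3}-\sum_j\log\rho_j-\sum_k\log R_k-\Phi_P.$$
On the torus, $\log\|e\|$ is given by (2.1). Comparing the two expressions, we obtain Theorem A with the constant
$$\log\chi+g\log4\pi-\log E_{g,n}+\frac\chi6\Big(\widehat v_{0,3}+12\zeta'(-1)-\frac12\Big).$$
By (2.2) and $n=\chi+2-2g$, this constant equals $c_{g,n}$. ∎

## 4. Unfolding the height: a proof of Theorem B

In this section we apply Proposition 3.3 to sections whose divisors lie in the boundary. This proves Theorem B and gives an integral formula for the mean of the analytic torsion.

*Proof of Theorem B.* The relation $\kappa=\sum m_\Delta\Delta$ gives a section $s$ of some power $\kappa^N$ over $\mathbb Q$, with divisor $N\sum m_\Delta\Delta$. The stack $\overline{\mathscr M}_{g,n}$ is smooth over $\mathbb Z$ with irreducible fibers. So, after multiplying $s$ by a rational number, this is also its divisor over $\mathbb Z$.

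It follows that $s/\prod q_j^{Nm_j}$ restricts to a generator over $\mathbb Z$ of $\kappa^N$ at $X_P$. Also, $s/\prod w_j^{Nm_j}$ is a frame of $\kappa^N$ over $\mathbb D^d$. By Proposition 3.3, (2.4) and (3.2),
$$\frac1N\langle\log\|s\|\rangle_{P,x}=\sum_jm_j\log\rho_j-\chi\,\widehat v_{0,3}-\Phi_P.\tag{4.1}$$

By Theorem 2.1a), the pullback of $\overline\kappa$ under a clutching morphism is the exterior product of the bundles $\overline\kappa$ of the factors. That morphism has degree $2$ onto its image for a non-separating node and for the separating node of $\overline{\mathscr M}_2$. It has degree $1$ in the other cases. By the binomial formula,
$$\widehat{\deg}\big(\widehat c_1(\overline\kappa)^d\,|\,\Delta\big)=d!\,\widehat v(\Delta).$$
Now divide (2.3) by $N\,d!$, and evaluate the integral by (2.6) and (4.1). ∎

**Proposition 4.1.** *Let $g\le2$. For $g=1$, put $k_j=\frac1{12}$ if $\gamma_j$ is non-separating. For $g=2$, put $k_j=\frac1{10}$ if $\gamma_j$ is non-separating, and $k_j=\frac15$ if it separates two parts of genus $1$. Put $k_j=0$ in all other cases. Then*
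$$\mathbb E_{g,n}\Big[\log\frac{Z'(1)}\Xi\Big]=c_{g,n}+\frac1{6\,v_{g,n}}\,\mathscr I\Big[\Phi_P+\sum_j(1-12k_j)\log\rho_j+\sum_k\log R_k\Big].$$

*Proof.* For $g=1,2$, let $f$ be $\eta^{24}$ or $f_{10}$, of weight $N=12$ or $10$. Then $f\,\Omega^N$ is a section of $\lambda^N$ over $\mathbb Z$. Its divisor lies in the boundary and has the multiplicities $Nk_j$; see [Ig] for $g=2$. As above, $f/\prod w_j^{Nk_j}$ is a unit on $\mathbb D^d$, with value $\pm\prod\rho_j^{Nk_j}$ at the center. Hence
$$\big\langle\log|f|^{2/N}\big\rangle_{P,x}=2\sum_jk_j\log\rho_j.$$

Near the boundary, the convergence of the hyperbolic metrics keeps the $d\xi_k$ bounded away from $0$ and $\infty$. So, by Theorem 2.1a) and (2.1), the function $\log(Z'(1)/\Xi)$ has at most logarithmic singularities, and it is integrable. It remains to apply Theorem A and (2.6). ∎

## 5. Zeta values: proofs of Theorem C and Corollary 1.4

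We now reduce the $d$-fold integrals (1.5) to single integrals of elementary functions. Section 5.1 evaluates such single integrals. Section 5.2 treats the integration over one pair of pants. Section 5.3 proves Theorem C, and Section 5.4 contains the examples.

### 5.1. Finite part integrals

For $\nu\in\{\frac12,1,2\}$ let
$$\mathscr R_\nu:=\mathbb Q\big[t^{-1},\ \tanh(\nu t/2),\ \coth(\nu t/2)\big],$$
filtered by giving the three generators degree $1$. This ring contains $1/\sinh\nu t$ in degree $1$. It is stable under $\partial_t$, which raises the degree by at most $1$.

We write $\operatorname{fp}F$ for the constant term of $\int_\epsilon^MF\,dt$ as $\epsilon\to0$ and $M\to\infty$, discarding powers and logarithms of $\epsilon$ and $M$. We write $\operatorname{res}F$ for the coefficient of $t^{-1}$ in the expansion of $F$ at $0$, minus that in its expansion at $+\infty$.

**Lemma 5.1.** *If $F\in\mathscr R_\nu$ is odd and of degree at most $2k+1$, then $\operatorname{fp}F\in\mathscr Z_k+\mathbb Q\gamma_E$. If moreover $F\in t^{-1}\mathscr R_\nu$, then $\operatorname{fp}F+\gamma_E\operatorname{res}F\in\mathscr Z_k$.*

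*Proof.* Rescaling $t$ by $2$ multiplies $\operatorname{fp}$ and $\operatorname{res}$ by the same rational factor, up to adding an element of $\mathbb Q\log2$ to $\operatorname{fp}$. So we may take $\nu=1$. Put $T=\tanh(t/2)$ and $C=\coth(t/2)$.

The derivative of an element of $\mathscr R_1$ has rational $\operatorname{fp}$ and zero $\operatorname{res}$. The $j$-th derivatives of $T$ and $C$ are polynomials of degree exactly $j+1$ in $T$ and $C$ respectively. So integration by parts reduces $F$ to the functions $t^{-m}$ with $m$ odd, and $t^{-m}T$, $t^{-m}C$ with $m\le2k$ even. If $F\in t^{-1}\mathscr R_1$, only $m>0$ occurs. Since $T(t)=2C(2t)-C(t)$, we may omit $T$.

Now $\operatorname{fp}t^{-m}=\operatorname{res}t^{-m}=0$ and $\operatorname{fp}C=0$. The Mellin transform of $C-1$ is $2\Gamma(s)\zeta(s)$. Expanding it at $s=1-m$, for even $m\ge2$, gives
$$\operatorname{fp}(t^{-m}C)=-\frac2{(m-1)!}\Big(\zeta'(1-m)+\Big(\sum_{j<m}\frac1j-\gamma_E\Big)\zeta(1-m)\Big),\qquad\operatorname{res}(t^{-m}C)=-\frac{2\zeta(1-m)}{(m-1)!}.\tag{5.1}$$
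This proves the lemma. ∎

### 5.2. Integration over one pair of pants

Integrating by parts and using $\int_{\mathbb R}\frac{\pi\cos ut}{4\cosh^2(\pi u/2)}du=\frac t{\sinh t}$, we find
$$\int_0^\infty\Big(\frac1{1+e^{\pi(u+s)}}+\frac1{1+e^{\pi(u-s)}}\Big)\sin ut\,du=\frac1t-\frac{\cos st}{\sinh t}.$$
Averaging over $s\in[b-a,b+a]$ gives
$$\int_0^\infty\frac{\mathcal D(a,u+b)+\mathcal D(a,u-b)}2\,\sin ut\,du=\frac1t-K,\qquad K:=\frac{\sin at\,\cos bt}{at\,\sinh t}.\tag{5.2}$$
For pants of types 2 and h we use (5.2) with $b=0$. If $a=b=0$, then $K=1/\sinh t$.

A *monomial* in a length $x$ is either a power $x^{2k}$ or one of the *oscillating* functions $x^{2k}\cos\nu xt$ and $x^{2k-1}\sin\nu xt$, with $k\ge0$. Its degree is the exponent of $x$. Let $\mathscr E_\nu$ be the $\mathscr R_\nu$-module spanned by the products of monomials in distinct lengths.

In Construction 2.3, we call the interior curves of a removed pair of pants *new*, and its other boundaries *old*.

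**Lemma 5.2.** *Let $Q$ be of type 1 or 2, and let $\nu=1$. Take one monomial in each new length of $Q$. Integrate their product against the kernel of $Q$, with the measure $2x\,dx$ in each new length.*

*a) If no factor oscillates, the result is a rational polynomial in the squares of the old lengths.*

*b) If all factors oscillate, the result is $\mathcal L(t^{-1}-K)$ for a differential operator $\mathcal L\in\mathbb Q[t^{-1},\partial_t]$.*

*c) In general, the result is a $\mathbb Q[t^{-1}]$-combination of expressions as in a) and b). It lies in $\mathscr E_1$, and the degree increases by at most $2$ for each new curve.*

*d) If all factors have the form $x^{2k}\cos xt$, then $\mathcal L$ is formally skew-adjoint.*

*Proof.* Put $u=c$ in type 1 and $u=b+c$ in type 2. The kernel is then integrated over $u>0$ against a function $\psi(u)$. This function is $2u$ times a monomial, or the convolution on $[0,u]$ of two such functions. In both cases $\psi$ is odd.

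The Laplace transform of $\psi$ is rational, with poles among $0,\pm it$. By partial fractions, $\psi$ is a $\mathbb Q[t^{-1}]$-combination of odd powers of $u$ and of the functions $\partial_t^j\sin ut$. Only the former occur in case a), and only the latter in case b).

Now (5.2), its derivatives in $t$ and its Taylor coefficients at $t=0$ give a), b) and c). For the degree, each factor $2x$, the convolution, and the integration in $u$ raise it by at most $1$.

We turn to d). In type 1, $\psi$ is an odd power of $u$ times $\cos ut$. So $\mathcal L$ is a multiple of an odd power of $\partial_t$, which is skew-adjoint. In type 2, put $y=b-c$. Then
$$\psi(u)=\int_{-u}^up(u,y)\,(\cos ut+\cos yt)\,dy,$$
where $p$ is a polynomial that is odd in $b$ and in $c$. We may symmetrize $p$ in $b$ and $c$. It is then a polynomial in $u^2$ and $y^2$, and $p(y,u)=-p(u,y)$.

The term with $\cos ut$ again gives odd powers of $\partial_t$. For the other term we use
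$$\frac12\int_{-u}^uu^{2k}y^{2l}\cos yt\,dy=(-1)^{k+l}\,\partial_t^{2l}\,t^{-1}\,\partial_t^{2k}\sin ut.$$
Taking the adjoint of this operator exchanges $k$ and $l$. So the antisymmetry of $p$ proves d). ∎

The other values of $\nu$ follow by rescaling $t$. Type h reduces to type 1 by the substitution $u=2b$, which halves the frequency.

### 5.3. Proof of Theorem C

Malmstén's formula gives
$$\arg\Gamma(s+iy)=\int_0^\infty\Big(ye^{-t}-\frac{e^{-st}\sin yt}{1-e^{-t}}\Big)\frac{dt}t,\qquad s>0.$$
Insert it in (1.2), replacing $t$ by $2t$ in the four terms with $s=\frac12$. We obtain
$$\log r=2\log2+\int_0^\infty\Big(\frac{2\cos x_2t\,\cos x_3t}{\sinh t}-\coth\frac t2\Big)\frac{\sin x_1t}{x_1t}\,dt,\tag{5.3}$$
$$S=2\log2\sum_kx_k^2+\int_0^\infty\Big(\frac{4(1-\prod_k\cos x_kt)}{\sinh t}-2\coth\frac t2\sum_k(1-\cos x_kt)\Big)\frac{dt}{t^2},\tag{5.4}$$
$$\log R(0,x_2,x_3)=4\log2+2\int_0^\infty\frac{\cos x_2t\,\cos x_3t-1}{\sinh t}\,dt.\tag{5.5}$$

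**Proposition 5.3.** *Let $n\ge1$. Let $W$ be one of the products of kernels in $W_P$, and let $Q$ be a pair of pants of $P$. If $G$ is one of the functions $S$, $\log r$, $x_1^2\log r$, evaluated on $Q$, then*
$$\int W\,G\prod_j2x_j\,dx_j\in\mathscr Z_{d+1}.$$
*If $G=\log R$ at a cusp of $Q$, the integral lies in $\mathscr Z_{d+1}+\mathbb Q\gamma_E$.*

*Proof.* By Lemma 5.2a), the terms with $\log2$ in (5.3)–(5.5) contribute to $\mathbb Q\log2$. Let $\mathfrak g(t,x)$ be the remaining integrand. It is odd in $t$ and has degree at most $3$. Except in (5.5), it has a factor $t^{-1}$.

The integrals $\int_0^M\mathfrak g\,dt$ are bounded, uniformly in $M$, by a polynomial in $x$, times $1/x_1$ in the case of $\log r$. By dominated convergence, we must therefore compute
$$\int_0^\infty H(t)\,dt,\qquad H(t):=\int W\,\mathfrak g(t,x)\prod_j2x_j\,dx_j.$$
We fix $t$ and integrate over the new curves of each pair of pants, in the order opposite to their removal. A component that was already a pair of pants counts as having kernel $1$ and no new curves.

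Every curve has only two sides. Hence, when we reach a given pair of pants, the function produced so far does not depend on its old lengths.

**Step 1: before $Q$.** By Lemma 5.2a), these integrations produce a rational polynomial in the squared lengths.

**Step 2: at $Q$.** If $Q$ has no new curves, we obtain an element of $\mathscr E_1$. Assume that it has some.

The function $\mathfrak g$ contains one *cubic* term, a rational multiple of
$$\frac{t^{-k}}{\sinh t}\,\varphi_1\varphi_2\varphi_3.$$
There is one factor $\varphi_l\in\{\cos xt,\ x\sin xt,\ x^{-1}\sin xt\}$ for each boundary of $Q$, and we let $\varphi_1$ belong to the root $a$.

Each other term of $\mathfrak g$ involves at most one length. If it involves one, its coefficient is a multiple of $t^{-k}\coth(t/2)$, which lies in both $\mathscr R_1$ and $\mathscr R_{1/2}$. By Lemma 5.2c), these other terms produce elements of $\mathscr E_1+\mathscr E_{1/2}$. The second summand arises only in type h.

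By Lemma 5.2b), the cubic term produces a sum of expressions
$$\frac{t^{-k}}{\sinh t}\,\varphi_1(a)\,\varphi_2(b)\,\mathcal L\big(t^{-1}-K\big),\tag{5.6}$$
multiplied by even polynomials in the other lengths. The factor $\varphi_2(b)$ is present only in type 1. In type h we first write $\varphi_2\varphi_3$ as a constant plus a multiple of an oscillating monomial in $u=2b$; the constant contributes to $\mathscr E_1$.

The part of (5.6) containing $\mathcal L(t^{-1})$ lies in $\mathscr E_1$. In the part containing $\mathcal LK$, expand by the Leibniz rule and use the double angle formulas in $a$ and $b$. The function $\frac1{\sinh t}\,\partial_t^j\frac1{\sinh t}$ is a polynomial of degree $j+2$ in $\coth t$. So this part lies in $\mathscr E_2$, with one exception: if $\varphi_1(a)=a^{-1}\sin at$, the function $a^{-2}\sin^2at$ can occur.

The exception arises only when $G=\log r$ with the root as first argument. Then $\varphi_2$ and $\varphi_3$ are cosines, and the part in question is a multiple of $K\,\mathcal LK$. By Lemma 5.2d), $\mathcal L$ is skew-adjoint. Hence
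$$K\,\mathcal LK=\partial_t\mathcal B,$$
where $\mathcal B$ is a quadratic form in the $t$-derivatives of $K$, with coefficients in $\mathbb Q[t^{-1}]$.

**Step 3: after $Q$.** By Lemma 5.2c), the remaining integrations preserve each $\mathscr E_\nu$. In the last one all old boundaries are cusps, so the outcome lies in $\mathscr R_\nu$.

It remains to follow $\mathcal B$. Its Laurent coefficients at $t=0$ are rational polynomials in the squared lengths, and it decays exponentially as $t\to\infty$. The remainders in both statements are polynomially bounded in the lengths, and the same holds for $\partial_t\mathcal B$. By Lemma 5.2a), the remaining integrations turn $\mathcal B$ into a function $\widetilde{\mathcal B}(t)$ that has a rational Laurent expansion at $0$ and decays exponentially. So $\partial_t\widetilde{\mathcal B}$ has rational $\operatorname{fp}$ and zero $\operatorname{res}$.

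We have shown that
$$H=H_{1/2}+H_1+H_2+\partial_t\widetilde{\mathcal B},\qquad H_\nu\in\mathscr R_\nu,\qquad\deg H_\nu\le2d+3.$$
Since $H$ is odd, we may replace each summand by its odd part. Lemma 5.1 then gives $\int_0^\infty H\,dt=\operatorname{fp}H\in\mathscr Z_{d+1}+\mathbb Q\gamma_E$.

If $\mathfrak g$ has a factor $t^{-1}$, so does each $H_\nu$. Moreover $\operatorname{res}H=0$, because the integral of $H$ converges at both ends. The second part of Lemma 5.1 then removes $\gamma_E$. ∎

*Proof of Theorem C.* The integrands in Theorem B and Proposition 4.1 are rational combinations of the functions in Proposition 5.3. Those in Theorem B do not involve the cusp terms $\log R_k$. The numbers $v_{g,n}$ are rational, and $\widehat v_{0,3}\in\mathscr Z_1$. So 1) follows from Theorem B by induction on $d$. Since $c_{g,n}-\log(\pi\chi)\in\mathscr Z_1$, part 2) follows from Proposition 4.1. ∎

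### 5.4. Proof of Corollary 1.4

For $(g,n)=(0,4)$ there are three types of $P$, each with $W_P=2/(1+e^{\pi x})$. So $\mathscr I$ is integration against the probability measure $12x\,dx/(1+e^{\pi x})$.

Keep $T$ and $C$ from Lemma 5.1, and put $h=1/\sinh t$ and $F=t^{-1}-h$. By (5.3),
$$\log\rho=4\log2+L,\qquad L(x):=-2\int_0^\infty T\,\frac{\sin xt}{xt}\,dt,\qquad\Phi=x^2L-\int_0^x2y\,L(y)\,dy.$$
By (5.2) and (5.5),
$$\mathscr I[L]=-12\int_0^\infty TF\,\frac{dt}t,\qquad\mathscr I[\Phi]=12\int_0^\infty T\Big(F''-\frac{2F'}t+\frac1{3t}\Big)\frac{dt}t,$$
$$\mathscr I[\log R_k]=4\log2+2\int_0^\infty(6F'-1)\,h\,dt.$$

We integrate by parts, using
$$2h=C-T,\qquad Th=T',\qquad Th'=\tfrac12T''+\tfrac14(T-C),\qquad Th''=\tfrac13T'''+\tfrac16T'-\tfrac12C'.$$
Put $I_m=\operatorname{fp}(t^{-m}T)$. From (5.1),
$$I_2=-6\zeta'(-1)-\tfrac23\log2+\tfrac12(1-\gamma_E),\qquad I_4=-5\zeta'(-3)+\tfrac2{45}\log2-\tfrac1{24}\big(\tfrac{11}6-\gamma_E\big).$$
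The results are
$$\mathscr I[L]=-6,\qquad\mathscr I[\log R_k]=-24\zeta'(-1)-2\gamma_E-2\log2,$$
$$J:=\mathscr I[\Phi]=96I_4+8I_2+\tfrac23=-480\zeta'(-3)-48\zeta'(-1)-\tfrac{16}{15}\log2-\tfrac83.$$

Theorem B and Proposition 4.1 now read
$$2\,\widehat v_{0,4}=4\,\widehat v_{0,3}+J+2-\tfrac43\log2,$$
$$\mathbb E_{0,4}[\log Z'(1)]=c_{0,4}+\tfrac16\big(J+4\log2-6+4\,\mathscr I[\log R_k]\big).$$
These are the first and third formulas of the corollary.

For $(g,n)=(1,1)$, we have $W_P=2/(1+e^{2\pi x})$ and $|\operatorname{Aut}P|=2$. In the variable $2x$, the measure defining $\mathscr I$ is therefore $\frac1{24}$ times the previous one. Formula (5.3) gives $\log\rho=2L(2x)$, and hence $\Phi_P(x)=\frac12\Phi(2x)$. Theorem B reads
$$2\,\widehat v_{1,1}=\tfrac1{12}\widehat v_{0,3}+\tfrac1{48}(J+2),$$
which is the second formula. ∎
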